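\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,times,amsmath,amsthm,amssymb,enumerate}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cg}{\mathrm{cg}}
\newcommand{\mass}{\mathrm{mass}}
\newcommand{\dlog}{\mathrm{dlog}}
\newcommand{\Det}{\mathrm{det}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{A note on the non-existence of curves of small gonality on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
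\begin{abstract}
Using a $p$-adic obstruction, we show that a very general complete intersection of dimension $n$ and multidegree $d_1 \leq \dots \leq d_r$, in any characteristic, has covering gonality at least $(d_1-n)d_2\cdots d_r$. This extends Lazarsfeld's bound for curves to all dimensions. Multiplicative bounds in arbitrary dimension and codimension were previously known only in characteristic $0$ and for sufficiently large degrees.
\end{abstract}
\maketitle

\section{Introduction}

The gonality of an integral curve is the least degree of a map from its normalisation onto $\P^1$. It is the simplest numerical measure of irrationality, and it extends to higher dimensions as follows:

\begin{definition}
\label{def:cg}
Let $X$ be an integral variety of positive dimension over a field $K$. The {\em covering gonality} $\cg(X)$ is the least integer $c$ with the following property: for some algebraically closed extension $\Omega$ of $K$, there is an integral curve $C \subset X_\Omega$ of gonality $c$ and a point of $C(\Omega)$ lying over the generic point of $X$.
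\end{definition}

Over an uncountable algebraically closed field, this is the least gonality of a curve through a very general point. It bounds from below the degree of any dominant rational map $X \dashrightarrow \P^{\dim(X)}$.

Now let $X \subset \P^{n+r}$ be a smooth complete intersection of dimension $n$ and multidegree $d_1 \leq \dots \leq d_r$. Over $\C$, Lazarsfeld proved $\cg(X) \geq (d_1-1)d_2\cdots d_r$ when $n=1$ \cite{Laz}, while Bastianelli, De Poi, Ein, Lazarsfeld and Ullery proved $\cg(X) \geq d_1-n$ when $r=1$ \cite{BDELU}. The second argument uses traces of canonical forms. It applies for any $r$, but gives only the additive bound $\sum d_j - n - r + 1$, and \cite[\S 4]{BDELU} poses the problem of finding bounds that are multiplicative, as for curves. After the partial results of \cite{Sta,Che,LSU}, Chen, Church and Zhao \cite{CCZ} gave an asymptotic answer over $\C$: a very general $X$ satisfies $\cg(X) \geq (1-\epsilon)d_1\cdots d_r$ once all $d_j$ are large in terms of $n$, $r$ and $\epsilon$.

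In characteristic $p$, a family of curves may cover $X$ inseparably, and then it kills all canonical forms. This does happen: the Fermat surface of degree $p+1$ is unirational for odd $p$ \cite{Shi}. The best bound we know of for very general $X$ is Smith's $\cg(X) \geq \frac{1}{2}(\sum d_j - n - r + 2)$ \cite{Smi}, which falls short by a factor of two even for hypersurfaces.

We solve the problem for every multidegree and in every characteristic. Put
\[ \beta(n) = \beta(n;d_1,\dots,d_r) := \min \Big\{ \prod_{j=1}^r (d_j-k_j) \ \Big|\ k_j \in \Z, \ 0 \leq k_j < d_j, \ \sum_{j=1}^r k_j \leq n \Big\}. \]
We call a complete intersection {\em very general} if the coefficients of its equations are algebraically independent over the prime field.

\begin{theorem}
\label{thm:main}
Let $X \subset \P^{n+r}$ be a very general complete intersection of dimension $n \geq 1$ and multidegree $d_1 \leq \dots \leq d_r$ over an algebraically closed field of any characteristic. Then
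\[ \cg(X) \geq \beta(n) \geq (d_1-n)d_2\cdots d_r. \]
More generally, every integral subvariety $Z \subset X$ of dimension $m \geq 1$ satisfies $\cg(Z) \geq \beta(2n-m)$.
\end{theorem}

The inequality $\beta(n) \geq (d_1-n)d_2\cdots d_r$ comes from $\prod(1-k_j/d_j) \geq 1 - n/d_1$, and it is an equality if $d_1 > n$. As $\cg(X) \leq d_1\cdots d_r$, the theorem determines the covering gonality, and also the degree of irrationality, up to a factor $1-n/d_1$ that does not depend on $r$. It applies to small degrees as well: for an intersection of $r \geq n$ quadrics it gives $\cg(X) \geq 2^{r-n}$. Taking $m=1$ shows that {\em every} curve on $X$ has gonality at least $(d_1-2n+1)d_2\cdots d_r$. One has $\beta(n) > 1$ exactly when $X$ is not Fano, so we also recover the theorem of Riedl and Woolf \cite{RW} that such an $X$ is not uniruled. We do not determine the exact value of $\cg(X)$; see Remark \ref{rmk:open}.

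\subsection*{A summary of the proof}
Consider a hypersurface of degree $d$ with function field $F$. A covering family of curves of gonality $c$ gives a finite extension $E/F$ which has degree $c$ over a ruled field $L$. In characteristic $p$ the extension $E/F$ can kill canonical forms, much as finite extensions kill local cohomology. Bhatt \cite{Bha} overcame the latter difficulty by lifting classes to $p$-adic cohomology, where a trace argument shows that they survive every finite extension. We apply his idea to forms.

After specialising to a hypersurface $\ell_1\cdots\ell_d = t$, we have a supply of logarithmic canonical forms, and these lift to de Rham--Witt forms of every length. The residues of the lifts are integers. Since the traces to $L$ vanish, these integers define cocycles on a simplex with $d$ vertices. The cocycles cannot all be zero, because $[E:F]$ is non-zero in $\Z_p$, even when it is zero in $\F_p$. A non-zero cocycle has large support, and each face in the support accounts for part of the degree $[E:L]$. For a complete intersection, we repeat the argument on each of these faces with the next equation, and the bounds multiply. The case of characteristic $0$ follows by reduction modulo $p$.

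Some of the other ingredients also have precedents. Degenerations to unions of hyperplane sections are used in \cite{CCZ}, and de Rham--Witt forms are used in \cite{CL} to track divisibility on complete intersections. Our use of the simplex is a higher dimensional relative of Baker's specialisation lemma \cite{Bak}. The passage from $X$ to its subvarieties is the Grassmannian argument of Riedl and Yang \cite{RY}. The function $\beta$ is the one occurring in the Alon--F\"uredi theorem \cite{AF}.

\subsection*{Notation}
Throughout, $k$ is an algebraically closed field of characteristic $p > 0$. A {\em function field} is a finitely generated extension of $k$, and its {\em dimension} is its transcendence degree. We write $K^M_i$ for Milnor $K$-theory and $\kappa(v)$ for the residue field of a valuation $v$. For an element $s$ of a finite totally ordered set $T$, put $\varepsilon(T,s) = (-1)^{\#\{s' \in T \,\mid\, s' > s\}}$. If $\varphi$ is a $\Z$-valued function on the $m$-element subsets of a totally ordered set, its coboundary is the function
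\[ \delta\varphi(T) = \sum_{s \in T} \varepsilon(T,s)\, \varphi(T-s) \]
on $(m+1)$-element subsets.

\section{Proof}

\subsection{Remarks on residues and traces}

A {\em prime divisor} of a function field $F$ is a normalised discrete valuation $v$, trivial on $k$, such that $\kappa(v)$ has transcendence degree $\dim(F)-1$. Its valuation ring is essentially of finite type over $k$ \cite[VI, \S 14]{ZS}. Hence $\kappa(v)$ is a function field, and the valuation ring has finite normalisation in every finite extension of $F$.

A {\em flag} of length $m$ (a Parshin chain) is a sequence $v = (v_1,\dots,v_m)$, where $v_1$ is a prime divisor of $F$ and $v_{i+1}$ is a prime divisor of $\kappa(v_i)$. We identify $v$ with the composite valuation. The flag of length $0$ is the trivial valuation, and a flag is {\em full} if $m = \dim(F)$. If $u$ is a flag of $\kappa(v)$, we write $vu$ for the concatenation. The value group of $v$ is $\Z^m$ with the lexicographic order, canonically up to a unipotent change of basis. So for $f_1,\dots,f_m \in F^\times$ we may define $\Det_v(f_1,\dots,f_m) \in \Z$ as the determinant of the matrix with rows $v(f_i)$.

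Let $E/F$ be a finite extension. A flag $v'$ of $E$ restricts to a flag $v$ of $F$ of the same length. Write $e(v'/F)$ for the index of the value groups, and put $[v':F] = e(v'/F) \cdot [\kappa(v'):\kappa(v)]$. Then $\Det_{v'} = e(v'/F)\Det_v$ on elements of $F^\times$, and
\begin{equation}
\label{eq:degrees}
\sum_{v' \mid v} [v':F] = [E:F], \qquad [v'u':F] = e(v'/F) \cdot [u':\kappa(v)].
\end{equation}
The first formula follows by induction on the length from the finiteness of normalisation.

A prime divisor $v$ has a residue map $\partial_v : K^M_i(F) \to K^M_{i-1}(\kappa(v))$. It sends $\{f,g_2,\dots,g_i\}$ to $v(f)\{\bar{g}_2,\dots,\bar{g}_i\}$ if the $g$'s are units. The iterated residue of $\{f_1,\dots,f_m\}$ along a flag $v$ of length $m$ is $\Det_v(f_1,\dots,f_m)$, so we regard $\Det_v$ as a homomorphism $K^M_m(F) \to \Z$. We need the following standard results; see \cite[Chapters 7 and 9]{GS} and \cite[\S 2]{BK}.

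\begin{theorem}
\label{thm:milnor}
Let $L$ and $L_0$ be function fields.
\begin{enumerate}[(1)]
\item {\rm (Bass--Tate, Kato)} A finite extension $E/L$ has trace (or norm) maps $\Tr : K^M_i(E) \to K^M_i(L)$, given by multiplication by $[E:L]$ when $i=0$. For a prime divisor $w$ of $L$, one has $\partial_w \circ \Tr = \sum_{w' \mid w} \Tr \circ \partial_{w'}$.
\item {\rm (Milnor)} The residues at the closed points $P$ of $\A^1_{L_0}$ give a split exact sequence
\[ 0 \to K^M_i(L_0) \to K^M_i(L_0(z)) \to \bigoplus_P K^M_{i-1}(\kappa(P)) \to 0. \]
\item {\rm (Bloch--Kato--Gabber)} The map $\dlog$ identifies $K^M_i(L)/p^a$ with the group $W_a\Omega^i_{L,\log}$ of logarithmic de Rham--Witt forms. In particular, $K^M_i(L)/p^a = 0$ for $i > \dim(L)$.
\end{enumerate}
\end{theorem}

Symbols are alternating modulo $p^a$, since $\{f,f\} = \{f,-1\}$ and $-1$ is a $p^a$-th power in $k$. The next lemma is our $p$-adic substitute for the absence of canonical forms on a ruled variety.

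\begin{lemma}
\label{lem:ruled}
Let $L = L_0(z)$ be a function field of dimension $N$, with $z$ transcendental over $L_0$. Let $E/L$ be finite and let $\omega \in K^M_N(E)$. Assume that $\partial_v\omega$ is divisible by all powers of $p$ for each prime divisor $v$ of $E$ that is trivial on $L_0$. Then $\sum_{w' \mid w} \Det_{w'}(\omega) = 0$ for every full flag $w$ of $L$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:milnor} (1), all residues of $\Tr(\omega)$ on $\A^1_{L_0}$ vanish modulo $p^a$. By (2), the class of $\Tr(\omega)$ modulo $p^a$ comes from $K^M_N(L_0)/p^a$, and this group is $0$ by (3). Thus the integer $\Det_w(\Tr(\omega))$ is divisible by every $p^a$, so it is $0$. Full flags have residue field $k$, so repeated use of (1) identifies this integer with the stated sum.
\end{proof}

\subsection{Correspondences on a hyperplane arrangement}

We allow $n=0$ and $r=0$ in this subsection, and the $d_j$ need not be increasing.

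\begin{notation}
\label{not:arr}
Fix $n,r \geq 0$ and $d_1,\dots,d_r \geq 1$. Put $N = n+r$, $A = \A^N_k$ and $F = k(A)$. Let $I = I_1 \sqcup \dots \sqcup I_r$ be a totally ordered set with $\#I_j = d_j$ and $I_1 < \dots < I_r$. Choose affine linear functions $\ell_s$ on $A$, for $s \in I$, in general position: any $N+1$ or fewer members of the family consisting of the $\ell_s$ and the constant $1$ are linearly independent. Put
\[ t_j = \prod_{s \in I_j} \ell_s. \]
For $S \subset I$ with $\#S \leq N$, let $A_S \subset A$ be the affine space of dimension $N - \#S$ where the $\ell_s$ with $s \in S$ vanish. If $S \subset I_1$ and $\#S \leq n+1$, then the functions indexed by $I_2,\dots,I_r$ restrict to data of the same kind on $A_S$, with $(n,r)$ replaced by $(n+1-\#S,\,r-1)$.
\end{notation}

A flag $v$ of $F$ of length $\#S$ has {\em type $S$} if it is centred at the generic point of $A_S$ and the values $v(\ell_s)$, $s \in S$, are linearly independent. Let $y$ be a tuple of affine linear functions completing $(\ell_s)_{s \in S}$ to coordinates on $A$. Then $v$ has type $S$ exactly when it is trivial on $k(y)$ and these values are positive and independent. In that case $v$ is a monomial valuation: the $v(\ell_s)$ form a basis of its value group, and $\kappa(v) = k(A_S)$. Moreover $v(\ell_s) = 0$ for $s \notin S$, so a flag has at most one type. Put
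\[ c_S(v) = \Det_v\big((\ell_s)_{s \in S}\big) \in \{\pm 1\} \]
if $v$ has type $S$, and $c_S(v) = 0$ otherwise. The functions $c_S$ behave like oriented simplices:

\begin{lemma}
\label{lem:boundary}
Let $T \subset I$ have $m+1 \leq N$ elements, and let $v$ be a flag of $F$ of length $m$. Then
\[ \sum_u c_T(vu) = \sum_{s \in T} \varepsilon(T,s)\, c_{T-s}(v), \]
where $u$ runs through the prime divisors of $\kappa(v)$. At most two terms on the left are non-zero.
\end{lemma}
\begin{proof}
Let $y$ complete $(\ell_s)_{s \in T}$ to coordinates. We may assume that some $vu$ has type $T$, or that $v$ has type $T-s$ for some $s$. In both cases the $v(\ell_s)$, $s \in T$, are non-negative and generate the value group of $v$. The monomials in these $\ell_s$ of value $0$ are therefore the powers of a single Laurent monomial $z$. In both cases $v$ is trivial on $k(y,z)$. Since $F$ is generated over $k(y,z)$ by $m$ monomials with independent values, we get $\kappa(v) = k(y,z)$. If $vu$ has type $T$, then $u$ is trivial on $k(y)$ and $u(z) \neq 0$. So $u$ is the order of vanishing at $z = 0$ or at $z = \infty$.

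Suppose $v(\ell_s) > 0$ for all $s \in T$. Then both choices of $u$ give flags of type $T$, with opposite determinants, and $v$ has no type $T-s$. So both sides vanish. Otherwise $v(\ell_s) = 0$ for exactly one $s$, and we may take $z = \ell_s$. Then $v$ has type $T-s$, and only the order of vanishing at $z=0$ gives a flag of type $T$. Expanding its determinant along the row $(0,\dots,0,1)$ of $\ell_s$ gives $\varepsilon(T,s)c_{T-s}(v)$.
\end{proof}

We now transport these functions along finite correspondences. Signed multiplicities are needed for the induction.

\begin{definition}
\label{def:corr}
A {\em correspondence} $\Gamma$ consists of a function field $L$ of dimension $N$, elements $\tau_1,\dots,\tau_r \in L$, and a finite family of pairs $(E_\alpha,a_\alpha)$. Here $a_\alpha \in \Z$, and $E_\alpha$ is a field with finite $k$-embeddings $F \hookrightarrow E_\alpha \hookleftarrow L$ under which $t_j = \tau_j$ for all $j$. Put
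\[ \deg(\Gamma) = \sum_\alpha [E_\alpha:L], \qquad \mass(\Gamma) = \sum_\alpha a_\alpha [E_\alpha:F]. \]
For a flag $w$ of $L$ of length $m$ and an $m$-element subset $S \subset I$, put
\[ \varphi^\Gamma_w(S) = \sum_\alpha \sum_{w' \mid w} a_\alpha\, [w':F]\, c_S(w'|_F), \]
where $w'$ runs through the extensions of $w$ to $E_\alpha$. We say that $\Gamma$ is {\em null} if $\delta\varphi^\Gamma_w = 0$ for every full flag $w$ of $L$.
\end{definition}

We drop the superscript when $\Gamma$ is clear. For the trivial flag $w$, we have $\varphi_w(\emptyset) = \mass(\Gamma)$. Covering families of curves will give null correspondences, by the following result.

\begin{proposition}
\label{prop:null}
Let $E/F$ be a finite extension. Let $L = L_0(z) \subset E$ be a subfield of finite index, where $L_0$ contains $k(t_1,\dots,t_r)$ and $z$ is transcendental over $L_0$. Then the correspondence given by the single pair $(E,1)$ is null.
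\end{proposition}
\begin{proof}
Let $T = \{s_0 < \dots < s_N\} \subset I$. By general position, the $\ell_s$ with $s \in T$ form a basis of the affine linear functions, and $1 = \sum_{s \in T} \lambda_s\ell_s$ with all $\lambda_s \in k^\times$. Put
\[ \omega = \{\ell_{s_1}/\ell_{s_0},\dots,\ell_{s_N}/\ell_{s_0}\} \in K^M_N(F). \]

We first claim that every full flag $v$ of $F$ satisfies
\begin{equation}
\label{eq:omega}
\Det_v(\omega) = \sum_{i=0}^N (-1)^i c_{T-s_i}(v).
\end{equation}
By multilinearity, $\Det_v(\omega) = \sum_i (-1)^i \Det_v((\ell_s)_{s \in T-s_i})$. If $v$ has type $T-s_i$, then $v(\ell_{s_i}) = 0$, so only the $i$-th term survives and \eqref{eq:omega} holds. Conversely, suppose $\Det_v(\omega) \neq 0$. Then the $v(\ell_s)$, $s \in T$, are pairwise distinct, so their minimum is $v(1) = 0$. If it is attained at $s_i$, then the other values are positive and independent, so $v$ has type $T-s_i$. This proves \eqref{eq:omega}. For a full flag $w'$ of $E$ we have $[w':F] = e(w'/F)$, and hence
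\[ \delta\varphi_w(T) = (-1)^N \sum_{w' \mid w} \Det_{w'}(\omega). \]

It remains to check the hypothesis of Lemma \ref{lem:ruled}. Let $v$ be a prime divisor of $E$ that is trivial on $L_0$. If the $v(\ell_s)$, $s \in T$, are all equal, then $\partial_v\omega = 0$, so assume they are not. Choose a basis $y_1,\dots,y_N$ of the group generated by the $\ell_{s_i}/\ell_{s_0}$ such that $v(y_i) = 0$ for $i \geq 2$. Then
\[ \partial_v\omega \equiv \pm v(y_1)\{\bar{y}_2,\dots,\bar{y}_N\} \pmod{p^a}. \]
If $\bar{y}_2,\dots,\bar{y}_N$ are algebraically dependent over $k$, this symbol comes from a function field of dimension at most $N-2$. It then vanishes modulo $p^a$ by Theorem \ref{thm:milnor} (3).

Suppose instead that they are independent, and choose $s^* \in T$ with $v(\ell_{s^*})$ minimal. If $v(\ell_{s^*}) < 0$, divide $1 = \sum \lambda_s\ell_s$ by $\ell_{s^*}$ and reduce. This gives a non-trivial linear relation between distinct monomials in $\bar{y}_2,\dots,\bar{y}_N$, which is impossible. So $v(\ell_s) \geq 0$ for all $s \in T$, and therefore for all $s \in I$. At least one of these values is positive, since they are not all equal. Hence $v(t_j) > 0$ for some $j$, contradicting $t_j \in L_0$.
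\end{proof}

To bound the degree of a null correspondence, we pass to residue fields. Assume $r \geq 1$. Let $w$ be a flag of $L$ of length $m \leq n+1$ with $w(\tau_j) = 0$ for $j \geq 2$, and let $S \subset I_1$ have $m$ elements. We define a correspondence $\Gamma_{w,S}$ for the arrangement on $A_S$. Its field is $\kappa(w)$, with the residues of $\tau_2,\dots,\tau_r$ as distinguished elements. Its pairs are
\[ \big(\kappa(w'),\ a_\alpha\, e(w'/F)\, c_S(w'|_F)\big), \]
one for each $\alpha$ and each extension $w'$ of $w$ to $E_\alpha$ such that $w'|_F$ has type $S$. A flag has at most one type, so the definitions and \eqref{eq:degrees} give
\begin{equation}
\label{eq:residual}
\mass(\Gamma_{w,S}) = \varphi_w(S), \qquad \sum_S \deg(\Gamma_{w,S}) \leq \deg(\Gamma).
\end{equation}

\begin{lemma}
\label{lem:formulas}
Let $\Gamma$ be a correspondence, and let $w$ be a flag of $L$ of length $m$.
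\begin{enumerate}[(1)]
\item If $T \subset I$ has $m+1 \leq N$ elements, then $\delta\varphi_w(T) = \sum_u \varphi_{wu}(T)$, where $u$ runs through the prime divisors of $\kappa(w)$.
\item Assume $r \geq 1$, $m \leq n+1$, and $w(\tau_j) = 0$ for $j \geq 2$. Let $u$ be a full flag of $\kappa(w)$. Let $S \subset I_1$ and $S' \subset I - I_1$ satisfy $\#S + \#S' = N$. Then
\[ \varphi_{wu}(S \cup S') = 0 \ \text{ if } \#S < m, \qquad \varphi_{wu}(S \cup S') = \varphi^{\Gamma_{w,S}}_u(S') \ \text{ if } \#S = m. \]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The right hand side is a sum over all $\alpha$, all $w' \mid w$, and all prime divisors $u'$ of $\kappa(w')$. Fix $\alpha$ and $w'$, and put $v = w'|_F$. By \eqref{eq:degrees}, the numbers $[w'u':F]$ add up to $[w':F]$ as $u'$ runs through the extensions of a given prime divisor $u_0$ of $\kappa(v)$. So $w'$ contributes $a_\alpha[w':F]\sum_{u_0} c_T(vu_0)$. Now apply Lemma \ref{lem:boundary}.

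(2) Let $w'u'$ extend $wu$, and let $vu_0$ be its restriction to $F$, with $v$ of length $m$. Suppose $vu_0$ has type $S \cup S'$. Then $v(\ell_s) \geq 0$ for all $s \in I$. As $v(t_j) = 0$ for $j \geq 2$, we get $v(\ell_s) = 0$ for $s \in S'$. So the $v(\ell_s)$ with $s \in S$ generate the value group of $v$, which forces $\#S \geq m$. This proves the first formula.

If $\#S = m$, these values are independent and positive. Also $v$ is trivial on $k(\ell_s : s \in S')$, because $vu_0$ is monomial. Thus $v$ has type $S$, and $u_0$ has type $S'$ on $A_S$. Conversely, the concatenation of flags of types $S$ and $S'$ has type $S \cup S'$. The matrix of values is block triangular, so $c_{S \cup S'}(vu_0) = c_S(v)c_{S'}(u_0)$. The second formula now follows from \eqref{eq:degrees}.
\end{proof}

\begin{proposition}
\label{prop:bound}
A null correspondence $\Gamma$ with $\mass(\Gamma) \neq 0$ satisfies $\deg(\Gamma) \geq \beta(n;d_1,\dots,d_r)$.
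\end{proposition}
\begin{proof}
We use induction on $r$. If $r=0$, the bound is $1$, and $\Gamma$ has at least one pair since its mass is non-zero.

Let $r \geq 1$. Let $m$ be the largest integer in $[0,n+1]$ for which there are a flag $w$ of $L$ of length $m$ and an $m$-element subset $S_0 \subset I_1$ with $\varphi_w(S_0) \neq 0$. Such an $m$ exists because $\mass(\Gamma) \neq 0$. Fix $w$ and $S_0$. Some extension of $w$ restricts to a flag of type $S_0$ on $F$, so $w(\tau_j) = 0$ for $j \geq 2$.

{\em Step 1: $\delta\varphi_w(T) = 0$ for every $(m+1)$-element subset $T \subset I_1$.} If $m \leq n$, this follows from Lemma \ref{lem:formulas} (1) and the maximality of $m$.

Assume $m = n+1$. Choose $s_j \in I_j$ for $j \geq 2$, and put $S' = \{s_2,\dots,s_r\}$. For each $m$-element subset $S \subset I_1$, the functions $\ell_{s_2},\dots,\ell_{s_r}$ are coordinates on $A_S$. Let $u_S$ be the full flag of $k(A_S)$ obtained by setting them to zero in turn, so $c_{S'}(u_S) = 1$. Each $t_j/\ell_{s_j}$ is a unit at the point $A_{S \cup S'}$. It follows that $t_2,\dots,t_r$ are algebraically independent on $A_S$. It also follows that $u_S$ is the only flag of type $S'$ extending the flag $u_*$ of $k(t_2,\dots,t_r)$ obtained by setting $t_2,\dots,t_r$ to zero in turn. Taking $S = S_0$, we see that the residues of $\tau_2,\dots,\tau_r$ make $\kappa(w)$ a finite extension of $k(t_2,\dots,t_r)$.

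Let $u$ run through the extensions of $u_*$ to $\kappa(w)$. By Lemma \ref{lem:formulas} (2), and by \eqref{eq:degrees} applied to $u_S$,
\[ \sum_u \varphi_{wu}(S \cup S') = \sum_u \varphi^{\Gamma_{w,S}}_u(S') = \mass(\Gamma_{w,S}) = \varphi_w(S). \]
Moreover $\varphi_{wu}(T \cup S' - s_j) = 0$ for each $j \geq 2$. Indeed, $(wu)(\tau_j) > 0$, whereas $t_j$ is a unit for any flag whose type avoids $I_j$. As $\Gamma$ is null and $T \cup S'$ has $N+1$ elements, we obtain
\[ 0 = \sum_u \delta\varphi_{wu}(T \cup S') = (-1)^{r-1}\delta\varphi_w(T). \]

{\em Step 2: $m \geq 1$, and $\varphi_w(S) \neq 0$ for at least $d_1-m+1$ subsets $S \subset I_1$.} If $m=0$, then $\delta\varphi_w(\{s\}) = \mass(\Gamma) \neq 0$ for $s \in I_1$, contrary to Step 1. For each $s \in I_1 - S_0$, the equation $\delta\varphi_w(S_0 \cup \{s\}) = 0$ provides an $m$-element subset $S \subset S_0 \cup \{s\}$ with $s \in S$ and $\varphi_w(S) \neq 0$. These $d_1-m$ subsets are distinct from one another and from $S_0$.

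{\em Step 3: each $\Gamma_{w,S}$ is null.} Let $u$ be a full flag of $\kappa(w)$, and let $T' \subset I - I_1$ have $N-m+1$ elements. Expand $\delta\varphi_{wu}(S \cup T') = 0$ using Lemma \ref{lem:formulas} (2). The terms that omit an element of $S$ vanish, and the others add up to $\delta\varphi^{\Gamma_{w,S}}_u(T')$.

Put $k_1 = m-1$, so $0 \leq k_1 < d_1$ and $k_1 \leq n$. By \eqref{eq:residual} and Steps 2 and 3, at least $d_1-k_1$ of the $\Gamma_{w,S}$ are null with non-zero mass. The induction hypothesis and \eqref{eq:residual} now give
\[ \deg(\Gamma) \geq (d_1-k_1) \cdot \beta(n-k_1;d_2,\dots,d_r) \geq \beta(n;d_1,\dots,d_r). \qedhere \]
\end{proof}

\subsection{The main theorem}

The covering gonality of a geometrically integral variety is unchanged by extending the ground field. Hence all very general complete intersections of a given dimension, multidegree and characteristic have the same covering gonality. We translate Definition \ref{def:cg} into field theory as follows.

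\begin{lemma}
\label{lem:family}
Let $X$ be a geometrically integral projective variety of dimension $n \geq 1$ over a field $K$. There are a finite extension $E/K(X)$, a subfield $K \subset L_0 \subset E$, and an element $z \in E$ transcendental over $L_0$, such that $[E:L_0(z)] = \cg(X)$.
\end{lemma}
\begin{proof}
Spread out the normalisation of the curve in Definition \ref{def:cg}, together with its maps to $X$ and $\P^1$. We obtain an integral $K$-variety $B$ and a smooth family $\mathcal{C} \to B$ of geometrically connected projective curves. It comes with a finite flat map $\mathcal{C} \to \P^1_B$ of degree $\cg(X)$, and a dominant map $\mathcal{C} \to X$ that is finite on each curve.

If $\dim(B) > n-1$, the general fibre of $\mathcal{C} \to X$ has positive dimensional image in $B$. We may then replace $B$ by a component of a general hyperplane section, defined over a finite extension of $K$, without losing dominance. So we may assume $\dim(B) = n-1$. Take $E$ and $L_0$ to be the function fields of $\mathcal{C}$ and $B$.
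\end{proof}

The specialisation in the next proof is of a familiar kind; compare \cite{CS,Smi}. We use the ruled residue theorem \cite{Ohm}: if $v$ is a valuation of $L_0(z)$ and $\kappa(v)$ is transcendental over $\kappa(v|_{L_0})$, then $\kappa(v) = L_1(z_1)$ for a finite extension $L_1$ of $\kappa(v|_{L_0})$ and a transcendental element $z_1$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $c := \cg(X)$ is at least $\beta(n)$. If the ground field has characteristic $p$, put $k = \overline{\F}_p$ and $W = k[[\pi]]$. If it has characteristic $0$, pick any prime $p$, and put $k = \overline{\F}_p$, $W = W(k)$ and $\pi = p$. Choose functions $\ell_s$ in variables $x = (x_1,\dots,x_N)$ as in Notation \ref{not:arr}, and lift them to affine linear functions $\tilde{\ell}_s$ over $W$.

Let $G_j(x)$ be a polynomial of degree $d_j$ with indeterminate coefficients. Write $g$ for the list of all these coefficients, and let $\theta = (\theta_1,\dots,\theta_r)$ be further indeterminates. Consider the discrete valuation ring $R = W[\theta,g]_{(\pi)}$, with fraction field $K$, and the polynomials
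\[ f_j = \prod_{s \in I_j} \tilde{\ell}_s - \theta_j + \pi G_j \in R[x]. \]
Their coefficients are algebraically independent over the prime field. So we may assume that $X$ is the complete intersection that they define over $K$.

The functions $t_1,\dots,t_r$ are algebraically independent, since they are part of a system of parameters at a point of $A$. Thus $R[x]/(\pi,f_1,\dots,f_r)$ is a localisation of $k(g)[x]$ in which $\theta_j = t_j$, and $(\pi,f_1,\dots,f_r)$ is a prime ideal of height $r+1$ in $R[x]$. The local ring of $R[x]/(f_1,\dots,f_r)$ at this prime has positive dimension and maximal ideal $(\pi)$, so it is a discrete valuation ring. It defines a valuation of $K(X)$ which extends that of $R$ and has residue field $k(g)(x)$.

Choose $E$, $L_0$ and $z$ as in Lemma \ref{lem:family}, and extend this valuation to $E$. Write $\bar{E} \supset \bar{L} \supset \bar{L}_0$ for the residue fields of $E \supset L_0(z) \supset L_0$. Then $\bar{E}$ is finite over $k(g)(x)$, and $[\bar{E}:\bar{L}] \leq c$. The field $\bar{L}_0$ contains the residue field $k(g)(t_1,\dots,t_r)$ of $R$. Over that field, $\bar{L}$ has transcendence degree $n$, while $\bar{L}_0$ has transcendence degree at most $n-1$. By the ruled residue theorem, $\bar{L} = L_1(z_1)$ with $L_1 \supset \bar{L}_0$ and $z_1$ transcendental over $L_1$.

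Let $k'$ be the algebraic closure of $k(g)$ inside an algebraic closure of $\bar{E}$. Over $k'$, the fields $\bar{E}k' \supset (L_1k')(z_1)$ satisfy the hypotheses of Proposition \ref{prop:null}. They give a null correspondence of degree at most $c$ and of mass $[\bar{E}k':k'(x)] > 0$. Proposition \ref{prop:bound} yields $c \geq \beta(n)$.

Now let $Z \subset X$ have dimension $m \geq 1$, and put $c = \cg(Z)$. We follow \cite{RY}. Let $k_0$ be the algebraic closure of the prime field. Let $V_M$ be the affine space over $k_0$ of $r$-tuples of polynomials in $x_1,\dots,x_M$, of degrees at most $d_1,\dots,d_r$, that vanish at the origin. Call a scheme-theoretic point $\xi \in V_M$ {\em special} if, over some algebraically closed extension of $\kappa(\xi)$, the corresponding zero locus contains an integral curve of gonality at most $c$ through the origin.

Choose a curve of gonality $c$ through a point $q$ lying over the generic point of $Z$. In a standard affine chart containing $q$, translate $q$ to the origin. The equations of $X$ then give a special point $\xi \in V_N$. The original equations have $\dim(V_N)+r$ algebraically independent coefficients, and $q$ has transcendence degree at least $m$ over them. All these quantities are determined by $\xi$ and the $N$ coordinates of $q$. Hence $\xi$ has codimension at most $N-r-m = n-m$.

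Suppose $V_M$ has a special point of codimension $e$. Let $Y \subset V_{M+1}$ be the preimage of its closure under restriction to $x_{M+1} = 0$. Then $Y$ is irreducible of codimension $e$, and its generic point is special. So is the generic point of the closure of $\GL_{M+1} \cdot Y$. If that closure also has codimension $e$, then $Y$ is stable under $\GL_{M+1}$. But $Y$ is stable under adding tuples divisible by $x_{M+1}$, so it is then stable under adding tuples divisible by any $x_i$. These tuples span $V_{M+1}$, so $e=0$. Thus $V_{M+1}$ has a special point of codimension at most $\max(e-1,0)$.

After $n-m$ steps, we find that the generic point of $V_{N+n-m}$ is special. Translating by a generic vector gives a very general complete intersection of dimension $2n-m$, together with a curve of gonality at most $c$ through a point over its generic point. The first part of the proof now gives $c \geq \beta(2n-m)$.
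\end{proof}

\begin{remark}
The reduction of the symbol $\omega$ modulo $p$ is an ordinary logarithmic differential form. Using these forms alone, the proof of Proposition \ref{prop:null} would show only that $\delta\varphi_w \equiv 0 \pmod{p}$. The proof of Proposition \ref{prop:bound} could not then begin when $p$ divides $\mass(\Gamma) = [E:F]$, and we have no control over this degree. This is the point at which the $p$-adic lifts are needed, exactly as in \cite{Bha}. Shioda's example \cite{Shi} shows that Theorem \ref{thm:main} fails in characteristic $p$ if ``very general'' is replaced by ``smooth''.
\end{remark}

\begin{example}
\label{ex:sharp}
The bound is attained by the variety to which we specialised. Assume $n \geq 1$ and $\sum(d_j-1) \geq n$, and write $\beta(n) = \prod(d_j-k_j)$ with $\sum k_j = n$. Choose $S \subset I$ containing $k_j$ elements of $I_j$ for each $j$, and put $L = k(t_1,\dots,t_r)(\ell_s : s \in S) \subset F$. The field $L$ is generated by $n$ linear polynomials and $r$ polynomials of degrees $d_j-k_j$, and these are algebraically independent. By B\'ezout's theorem, $[F:L] \leq \beta(n)$. So the generic fibre of $(t_1,\dots,t_r) : \A^N \to \A^r$ has a map of degree at most $\beta(n)$ to $\A^n$, and Propositions \ref{prop:null} and \ref{prop:bound} force equality.
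\end{example}

\begin{remark}
\label{rmk:open}
By Example \ref{ex:sharp}, improving Theorem \ref{thm:main} would require more information than this special fibre contains. There is some room for improvement: a very general complex hypersurface of large degree $d$ has covering gonality roughly $d - 2\sqrt{n}$ \cite{BCFS}. We do not know whether $d_1\cdots d_r - \cg(X)$ is bounded in terms of $n$ and $r$ once all the degrees are large.
\end{remark}

\end{document}
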